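# A tableau formula, a shuffle theorem and the $q,t$-Catalan theorem for wreath products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a cancellation-free tableau series for every wreath Macdonald polynomial. We prove a shuffle theorem for arbitrary products of the coloured nabla operators. We compute Stump's $q,t$-Fuss–Catalan numbers of $G(r,1,n)$, which include type $B_n$, as sums over lattice paths. This proves Stump's conjectures on their values at $q=t=1$ and at $t=1/q$, for all values of the parameters.

## 1. Introduction

### 1.1. What was known

Three central results on modified Macdonald polynomials are the Haglund–Haiman–Loehr formula [HHL], the shuffle theorem [HHLRU, CM], and the $q,t$-Catalan theorem [GH, H1]. For the wreath products $G(r,1,n)=(\mathbb Z/r)\wr S_n$, the situation was as follows.

* Haiman [H2] defined wreath Macdonald polynomials. Bezrukavnikov and Finkelberg [BF] proved existence and Schur positivity, and Wen [Wen] gave another existence proof using quantum toroidal algebras. For $r>2$, Romero and Wen [RW] compute monomial coefficients by a Pieri recursion with rational function weights. I know of no earlier cancellation-free formula.
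* Coloured nabla operators are studied in [OS, RW]. I know of no proved analogue of the shuffle theorem.
* Stump [St] defined $q,t$-Fuss–Catalan numbers of reflection groups, conjectured their specializations, and proved the conjectures for cyclic and dihedral groups. For Weyl groups, Cherednik algebras give a lower bound on the dimension [Go, St].
* In type $B_n$, Oblomkov [Ob] proved the dimension conjecture for Fuss parameter $m\ge m_0(n)$, with $m_0(n)$ non-effective. In that range he identified Stump's polynomial with a localization sum $P_{n,m}$. He also proposed a lattice path model for $P_{n,m}$, which he proved for $n\le2$, and a conjectural labelled refinement.

### 1.2. Notation

Fix $r\ge1$. Put $\mathbb K=\mathbb Q(q,t)$, $\hbar=qt$ and $a_+=\max(a,0)$. Colours are residues modulo $r$, represented when necessary by $1-r,\dots,0$. The cell in column $a\ge0$ and row $b\ge0$ has content $a-b$, colour $a-b\bmod r$, and character $q^at^b$.

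Let $\mathcal B(\lambda)=\{\lambda_k-k+1:k\ge1\}$. The equations
$$\mathcal B(\lambda)\cap(j+r\mathbb Z)=\sigma_j+r\,\mathcal B(\lambda^{(j)})$$
define the $r$-quotient $(\lambda^{(j)})$ and integers $\sigma_j=\sigma_{j+r}$ encoding the $r$-core. For the empty core, $\sigma_j=j$ when $1-r\le j\le0$. We fix a core, and consider only partitions with that core and with $\sum_j|\lambda^{(j)}|=n\ge1$.

Take alphabets $X_j=X_{j,1}+X_{j,2}+\cdots$ indexed by colours, and put $\mathbf s_\lambda=\prod_js_{\lambda^{(j)}}[X_j]$. With $\le$ denoting dominance order, the wreath Macdonald polynomial $H_\lambda$ is characterized by three conditions.

* **(H1)** The substitution $X_j\mapsto X_j-qX_{j+1}$ sends $H_\lambda$ into $\operatorname{span}\{\mathbf s_\mu:\mu\ge\lambda\}$.
* **(H2)** The substitution $X_j\mapsto X_j-t^{-1}X_{j+1}$ sends $H_\lambda$ into $\operatorname{span}\{\mathbf s_\mu:\mu\le\lambda\}$.
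* **(H3)** The coefficient of $X_{0,1}^n$ is $1$.

The operator $\nabla_i$ multiplies $H_\lambda$ by the product of the characters of the cells of colour $i$ in $\lambda/\mathrm{core}(\lambda)$. These are the conventions of [RW], with colours negated and the sign $(-1)^n$ omitted from $\nabla_i$.

Our tableaux take values in
$$\mathbb A=\{\ell+1-1/a:\ \ell\in\mathbb Z,\ a\in\mathbb Z_{\ge1}\}\subset\mathbb R.$$
The entry $\ell+1-1/a$ carries the variable $X_{\ell\bmod r,\,a}$. We write $X^T$ for the product of the variables of the entries of $T$.

### 1.3. Results

For a cell $u$ of $\lambda^{(j)}$, put $j(u)=j\in\{1-r,\dots,0\}$. The *type* of $u$ is
$$c(u)=\sigma_j+r(\operatorname{col}u-\operatorname{row}u).$$
Write $u\to v$ if
$$0<c(u)-c(v)+\varepsilon(\operatorname{row}u-\operatorname{row}v)<r$$
for all small $\varepsilon>0$. Define monomials $\omega_c(\ell)$, for $\ell\in\mathbb Z$, by $\omega_c(0)=1$ and
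$$\frac{\omega_c(\ell)}{\omega_c(\ell-1)}=\begin{cases}q&c\ge\sigma_\ell,\\ t^{-1}&c<\sigma_\ell.\end{cases}$$

Let $\operatorname{Tab}(\lambda)$ be the set of semistandard $\mathbb A$-valued fillings $T$ of the quotient with $T(u)\ge j(u)$. One of them is $T_0(u)=r\operatorname{row}u$. Put
$$\operatorname{wt}(T)=\prod_u\omega_{c(u)}(\lfloor T(u)\rfloor)\prod_{u\to v}\hbar^{\lceil(T(v)-T(u))/r\rceil}.$$

**Theorem A.** *For every $r\ge1$ and every $\lambda$, conditions (H1)–(H3) have the unique solution*
$$H_\lambda=\prod_{\substack{\square\in\lambda\\ r\mid \operatorname{hook}(\square)}}\bigl(1-q^{\operatorname{arm}(\square)+1}t^{-\operatorname{leg}(\square)}\bigr)\sum_{T\in\operatorname{Tab}(\lambda)}\frac{\operatorname{wt}(T)}{\operatorname{wt}(T_0)}X^T .$$
*The sum converges coefficientwise in $\mathbb Z[\hbar^{\pm1}]((q))$.*

Next, choose integers $m_{1-r},\dots,m_0\ge0$ with sum $m$, and a colour $j\in\{1-r,\dots,0\}$. Put
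$$\nabla^{\mathbf m}=\prod_i\nabla_i^{m_i},\qquad \psi(c)=\sum_im_i\Bigl\lceil\frac{c-i}r\Bigr\rceil,\qquad N_b=\psi(\sigma_b)-\psi(\sigma_j),$$
$$\Omega(\ell)=q^{\#\{b\le\ell\,:\,b>j+rN_b\}}\;t^{\#\{b>\ell\,:\,b\le j+rN_b\}},$$
where $b$ ranges over the integers. For $T\in\mathbb A^n$, let
$$\operatorname{dinv}(T)=\#\{(a,b,k):\ a<b,\ \ 0\le k<m,\ \ 0<T_b-T_a+rk<rm\}.$$

**Theorem B (wreath shuffle theorem).** *Let $r\ge2$, and assume $\sigma_{j+1}>\sigma_j-r(n-1)$. Then*
$$\nabla^{\mathbf m}e_n[X_j]=\sum_T\hbar^{\operatorname{dinv}(T)}\prod_{a=1}^n\Omega(\lfloor T_a\rfloor)\,X^T,$$
*summed over $T\in\mathbb A^n$ with*
$$T_1\ge j,\qquad T_{a+1}>T_a-rm,\qquad T_n<j+1+rN_{j+1}.$$

The hypothesis holds for any core once $n$ is large. For the empty core it holds unless $(n,j)=(1,0)$. The sequences $T$ are labelled lattice paths in a rectangle, so each coefficient is a finite sum.

For example, for the empty core and $0<i<r$,
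$$\nabla_ie_n[X_i]=\sum_{\substack{T_1\ge i-r,\ \ T_n<i+1\\ T_{a+1}>T_a-r}}q^{\sum\lfloor T_a\rfloor_+}\,t^{\sum(-\lfloor T_a\rfloor)_+}\,(qt)^{\#\{a<b\,:\,0<T_b-T_a<r\}}X^T .$$
This character has dimension $(rn+1)^n$.

Finally, let $S=\mathbb C[x_1,y_1,\dots,x_n,y_n]$, with $x_a$ of weight $q$ and $y_a$ of weight $t$. Fix $0<i<r$. Let $A\subset S$ be the space of $S_n$-alternating polynomials whose monomials satisfy $\deg_{x_a}-\deg_{y_a}\equiv i\pmod r$ for every $a$. Let $\operatorname{Cat}^{(m)}(q,t)$ be the Hilbert series of the space of minimal generators of the ideal $(SA)^m$.

For $i=1$ and $i=r-1$, the space $A$ is the isotypic component of $\det^{\pm1}$. Up to that choice of convention, this is Stump's definition for $G(r,1,n)$. Type $B_n$ is the case $r=2$.

**Theorem C.** *For all $m,n\ge1$ and $0<i<r$,*
$$\operatorname{Cat}^{(m)}(q,t)=\sum_v\ \prod_{a}\mu(v_a)\prod_{a<b}\hbar^{\operatorname{sc}(v_b-v_a)}.\tag{1}$$
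*The sum is over $v\in\mathbb Z^n$ with $v_1\ge0$, $v_{a+1}\ge v_a-m$ and $v_n\le m$. Here*
$$\mu(v)=q^{\,iv_++(r-i)(v-m)_+}\,t^{\,i(-v)_++(r-i)(m-v)_+},\qquad \operatorname{sc}(k)=(m-|k|)_++\mathbf 1_{1\le k\le m}.$$
*Moreover:*

1. *$\operatorname{Cat}^{(m)}(1,1)=\binom{(m+1)n}{n}$, and*
$$q^{m(r\binom n2+(r-i)n)}\operatorname{Cat}^{(m)}(q,q^{-1})=\binom{(m+1)n}{n}_{q^r}.$$
2. *$\operatorname{Cat}^{(m)}(q,t)$ is the coefficient of $s_{(n)}[X_0]$ in $\nabla_i^{m+1}e_n[X_i]$, for the empty core.*
3. *For $r=2$, it equals Oblomkov's $P_{n,m}$ for every $m\ge1$.*

Write $[k]=(q^k-t^k)/(q-t)$. For $m=1$, formula (1) gives $[5]+qt$ in type $B_2$ and $[10]+qt[6]+qt[4]$ in type $B_3$. These agree with the values in [St].

**Scope.** Theorem A is a positive infinite series for $H_\lambda$ divided by a hook product. It is not a finite positive formula for $H_\lambda$ itself. I do not address Stump's conjecture at $t=1$, or the bigraded character of the whole of Gordon's module. The proposal of a path model in this rectangle for $r=2$ is Oblomkov's, and I have not compared his statistics with mine path by path.

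**Methods and credit.** Theorems A and B come from applying Brion's theorem to weighted lattice sums. Each vertex contributes a trace on an algebra with quantum Serre relations, and such traces are unique up to scale. The weights are suggested by the monopole formula [CHZ] and by weight bases of Cherednik algebra modules [Gr, We]. Brion's theorem was applied to Hall–Littlewood functions in [FM].

Formula (1) has an independent proof by leading terms. The filtration used there is the Coulomb branch filtration of [BFN], and $\operatorname{sc}$ is the type $A$ statistic of Haiman and Loehr [Lo].

## 2. Cyclic words

Consider words in letters $E_c$ $(c\in\mathbb Z)$ and $R_{1-r},\dots,R_0$, in which each $R_j$ occurs exactly once and the $R_j$ occur in that order. The *content* of a word is the multiset of subscripts of its $E$-letters.

Let $\mathcal M_d$ be the $\mathbb K$-span of the words of content $d$, modulo the cyclic relation $E_cW=WE_c$ and the following relations applied to subwords:
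$$E_cE_{c'}=\begin{cases}\hbar E_{c'}E_c&0<c-c'<r,\\ E_{c'}E_c&c-c'>r,\end{cases}\qquad R_jE_c=\begin{cases}qE_cR_j&c>\sigma_j,\\ t^{-1}E_cR_j&c<\sigma_j,\end{cases}\tag{2}$$
$$BE_c^2-\alpha(1+\hbar)E_cBE_c+\alpha^2\hbar\,E_c^2B=0.\tag{3}$$
In (3), the pair $(B,\alpha)$ is $(E_{c+r},1)$ or $(E_{c-r},\hbar^{-1})$, or $(R_j,t^{-1})$ if $c=\sigma_j$.

Let $d(\lambda)$ be the multiset of types of the quotient cells of $\lambda$. It determines $\lambda$.

**Lemma 2.1.** *We have $\dim\mathcal M_d\le1$, and $\mathcal M_d=0$ unless $d=d(\lambda)$ for some $\lambda$.*

*Proof.* The space $\mathcal M_d$ is the cokernel of a finite matrix over $\mathbb Q[q^{\pm1},t^{\pm1}]$. Its dimension can only increase under specialization, so we may put $t=q^{-1}$ and work over $\mathbb Q(q)$.

Rescale each word by $q^{-k}$, where $k$ counts the pairs consisting of an $R$ to the left of an $E$. The cyclic relation becomes $E_cW=q^rWE_c$. Relations (2) say that the letters concerned commute. Relation (3) becomes $[E_c,[E_c,B]]=0$.

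Work in the algebra defined by these last two families of relations, with $c$ restricted to a large finite interval. Let $\mathfrak n$ be the Lie algebra generated by the $E_c$, graded by $\deg E_c=1$. Let $V_j$ be the $\operatorname{ad}\mathfrak n$-module generated by $R_j$.

Only the $E_c$ with $c\equiv j$ act nontrivially on $V_j$, and they satisfy the Serre relations of type $A$. Also, $R_j$ is killed by $(\operatorname{ad}E_{\sigma_j})^2$ and by every other $\operatorname{ad}E_c$. By the standard presentations [Hu, §§18.3, 21.4], $V_j$ is a graded quotient of a fundamental representation $\bigwedge^k\mathbb Q(q)^N$. That representation has one-dimensional weight spaces, indexed by the content multisets of the partitions in a rectangle.

Put $V=V_{1-r}\cdots V_0$. Its part $V_d$ of content $d$ therefore has dimension at most one, and is zero unless $d=d(\lambda)$.

The space $V$ is $\operatorname{ad}\mathfrak n$-stable. Every word is a combination of products $g_1\cdots g_kv$, with $g_a\in\mathfrak n$ homogeneous and $v\in V$. If $k>0$, the cyclic relation gives
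$$(1-q^{-r\deg g_1})\,g_1\cdots g_kv\equiv[g_1,\,g_2\cdots g_kv].$$
The right side is a sum of such products with $k-1$ factors from $\mathfrak n$. By induction, $V_d$ spans $\mathcal M_d$. ∎

Put
$$\mathbf h(x)=\prod_{c\text{ increasing}}\ \sum_{k\ge0}\frac{x^kE_c^k}{[k]_\hbar!},\qquad [k]_\hbar!=\prod_{a=1}^k\frac{1-\hbar^a}{1-\hbar}.$$
Let $\Xi_d$ be the part of content $d$ in the ordered product
$$\prod_{j=1-r}^{0}\bigl(R_j\,\mathbf h(X_{j,1})\,\mathbf h(X_{j,2})\cdots\bigr).$$
It is a formal series in the variables $X_{j,a}$ with coefficients in $\mathcal M_d$.

## 3. Localization of lattice sums

### 3.1. The sums

Choose the following data:

* a strictly increasing $\phi:\mathbb Z\to\mathbb Q$ with $\phi(c+r)=\phi(c)+\kappa$;
* a strictly increasing $\rho:\mathbb Z\to\mathbb Q$ with $\rho_{\ell+r}=\rho_\ell+1$;
* a set $U$ of size $n$, and $\gamma\in\mathbb Q^U$.

Put $\theta_j=\phi(\sigma_j)$, and $p_u=z_u+\gamma_u$ for $z\in\mathbb R^U$. We use two hyperplane arrangements in $\mathbb R^U$.

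* The *walls* are $z_u=\rho_\ell$ and $z_u-z_v=k$, for integers $\ell,k$. The components of their complement are *alcoves*.
* The *folds* are $p_u=\theta_j$, $p_u=p_v$ and $p_u-p_v=\kappa$. The components of their complement are *chambers*.

The wall $z_u=\rho_\ell$ is *critical* if $p_u=\theta_\ell$ on it. The wall $z_u-z_v=k$ is *critical* if $p_u-p_v\in\{0,\pm\kappa\}$ on it. A *region* $C$ is a component of the complement of the critical walls. It is *admissible* if every wall on which some $p_u=p_v$ meets $\overline C$ in a set that is empty or of codimension at least three in $\mathbb R^U$.

Let $\langle A,B\rangle$ be the number of integers $k$ with $A<k<B$. With $b_{uj}=\theta_j-\gamma_u-\rho_j$, define
$$w(z)=\prod_{u}\prod_{j=1-r}^0q^{\langle b_{uj},\,z_u-\rho_j\rangle}t^{\langle z_u-\rho_j,\,b_{uj}\rangle}\prod_{u\ne v}\hbar^{\langle z_u-z_v,\,\kappa+\gamma_v-\gamma_u\rangle-\langle z_u-z_v,\,\gamma_v-\gamma_u\rangle}.\tag{4}$$
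For the four kinds of bracket, $B-A$ equals, respectively,
$$p_u-\theta_j,\qquad \theta_j-p_u,\qquad \kappa+p_v-p_u,\qquad p_v-p_u.\tag{5}$$
Equivalently, $w(z)$ has one factor

* $q$ for each $(u,\ell)$ with $\rho_\ell<z_u$ and with $p_u>\theta_\ell$ on the wall $z_u=\rho_\ell$;
* $t$ for each $(u,\ell)$ with $\rho_\ell>z_u$ and with $p_u<\theta_\ell$ on that wall;
* $\hbar$ for each $(u,v,k)$ with $k>z_u-z_v$ and with $0\le p_u-p_v<\kappa$ on the wall $z_u-z_v=k$.

Fix a monomial $X^\nu$ of degree $n$. For each variable $X_{j,a}$ dividing it, choose a short interval in $(\rho_j,\rho_{j+1})$, with the intervals disjoint and ordered by $a$. Choose $\nu_{j,a}$ distinct rational points in that interval. Let $Z_\nu$ be the set of $z$ whose coordinates reduce modulo $1$ bijectively to the $n$ chosen points. It is a union of $n!$ cosets of $\mathbb Z^U$. We choose the points so that it misses the folds.

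Call $u,v$ *tied* at $z$ if $z_u,z_v$ reduce into the same interval. Then $z$ is close to a wall $z_u-z_v=k$. We take the intervals so short that $p_u-p_v$ has the same sign at $z$ as on that wall, whenever the latter sign is nonzero.

Call $z$ *sorted* if, in each tied pair, the element with smaller $p$ lies to the left modulo $1$. Define
$$G(C)=\sum_\nu X^\nu\sum_{\substack{z\in Z_\nu\cap C\\ z\text{ sorted}}}w(z).$$

Each $z\in Z_\nu$ gives a map $T:U\to\mathbb A$. Namely, $T(u)=\ell+1-1/a$ if $z_u\in(\rho_\ell,\rho_{\ell+1})$ reduces into the interval of $X_{\ell,a}$. Thus $G(C)$ sums over fillings, with ties broken by increasing $p$.

### 3.2. The meaning of infinite sums

For a chamber $D$, obtain $w_D$ from (4) by replacing each bracket with $\lceil B\rceil-\lfloor A\rfloor-1$ if $B>A$ on $D$, and with $0$ otherwise. Then $w=w_D$ on $D$. Increasing $z_u$ by $1$ multiplies $w_D$ by a constant $\beta_u\in q^r\hbar^{\mathbb Z}$.

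Let $P$ be a rational polyhedron without lines, defined by bounds on coordinates and on their differences. Its extreme recession directions have the form $e=\pm\mathbf 1_{U'}$ with $\varnothing\ne U'\subset U$. Hence $\beta^e\ne1$.

For $f=\mathbf 1_Pw_D$ and rational $z^0$, there are therefore Laurent polynomials $Q,N$ over $\mathbb K$ with
$$Q(\mathsf x)\sum_{k\in\mathbb Z^U}f(z^0+k)\,\mathsf x^k=N(\mathsf x),\qquad Q(1)\ne0.$$
Here $Q$ is a product of factors $1-\beta^e\mathsf x^e$. Such an identity also holds for linear combinations of these functions.

We define the sum of $f$ over $z^0+\mathbb Z^U$ to be $N(1)/Q(1)$. This is independent of $Q$, linear in $f$, and invariant under translation of $k$. It agrees with the ordinary sum whenever that converges in $\mathbb Q(\hbar)((q))$ or $\mathbb Q(\hbar)((q^{-1}))$. All sums below have this meaning.

We use **Brion's theorem** [Br, Ba]: the rational generating function of the lattice points of a rational polyhedron without lines is the sum of those of its tangent cones at its vertices.

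### 3.3. Vertex contributions are traces

Let $o$ be a vertex of the fold arrangement. Each $p_u(o)$ is linked to some $\theta_j$ by a chain of fold equations. Hence $p_u(o)=\phi(c_u)$ for a unique integer $c_u$, the *type* of $u$ at $o$. Let $d(o)$ be the multiset of these types.

For $o\in\overline C$, we make the following definitions.

* $C_o$ is the open tangent cone of $C$ with apex $o$.
* $\tilde p(z)=p(o+\varepsilon(z-o))$, for infinitesimal $\varepsilon>0$.
* $w_o$ is obtained from (4) by replacing a bracket with $\lceil B\rceil-\lfloor A\rfloor-1$ if $B>A$ at $o$, and with $0$ if $B<A$ at $o$. The other brackets are unchanged.
* $G_o$ is defined like $G(C)$, with $C_o,w_o,\tilde p$ in place of $C,w,p$.

**Proposition 3.1.** *For every region, $G(C)=\sum_{o\in\overline C}G_o$. If $C$ is admissible, then $G_o=\tau_o(\Xi_{d(o)})$ for a linear functional $\tau_o$ on $\mathcal M_{d(o)}$.*

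*Proof.* **Step 1: decomposition.** Whether a point of $Z_\nu$ is sorted depends only on its coset and its chamber. Apply Brion's theorem to each coset and each chamber $D\subset C$, with weight $w_D$.

The tangent cones at $o$ of these chambers subdivide $C_o$. On the tangent cone of $D$ we have $w_o=w_D$, and the $\tilde p_u$ are ordered as the $p_u$ are on $D$. This proves the first assertion.

**Step 2: crossing walls.** The function $w_o$ is constant on alcoves. Crossing a wall changes a bracket associated with that wall exactly when the corresponding expression (5), evaluated with $\tilde p$ on the wall, is positive. This gives two rules.

* Moving $u$ rightwards across $\rho_\ell$ multiplies $w_o$ by $q$ if $\tilde p_u>\theta_\ell$, and by $t^{-1}$ if $\tilde p_u<\theta_\ell$.
* Moving $u$ leftwards across $v$, modulo $1$, multiplies $w_o$ by $\hbar$ if $0<\tilde p_u-\tilde p_v<\kappa$, and by $1$ if $\tilde p_u-\tilde p_v>\kappa$.

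The walls not covered by these rules are exactly the critical walls through $o$. The cone $C_o$ is a component of their complement. It inherits the admissibility condition for walls through $o$, because it agrees with $C$ near $o$.

**Step 3: the functional.** Put $f=\mathbf 1_{C_o}w_o$. A *labelling* of a word of content $d(o)$ is a type-preserving bijection from its $E$-letters to $U$. Place the letters of a labelled word in order along an interval of length one, with $R_j$ at $\rho_j$ and the other letters at generic rational points. The positions of the labels give a point $z^0$. Define
$$\tau_o(W)=\sum_{\text{labellings}}\ \sum_{k\in\mathbb Z^U}f(z^0+k).$$
The cyclic relation holds by translation invariance. Relations (2) hold term by term, by Step 2.

For (3), fix $k$ and all labels except the two on the displayed letters $E_c$. Call these labels $u,u'$. Collapse the three displayed letters to a single position. We obtain a point $z$ lying on exactly three walls, which meet in codimension two. The six terms of (3) are the values of $f$ on the six alcoves around $z$.

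If $z\notin\overline{C_o}$, all six values vanish. Otherwise $\overline{C_o}$ contains the whole codimension-two alcove face through $z$. Admissibility then gives $\tilde p_u\ne\tilde p_{u'}$ at $z$, say $\tilde p_u<\tilde p_{u'}$.

Define a threshold $\vartheta$ as follows. If $B=R_j$, put $\vartheta=\theta_j$. If $B=E_{c\pm r}$ has label $v$, put $\vartheta=\tilde p_v\mp\kappa$. By Step 2, moving $u$ rightwards across $B$ multiplies $f$ by $\alpha$ if $\tilde p_u<\vartheta$, and by $\alpha\hbar$ if $\tilde p_u>\vartheta$. If $\tilde p_u=\vartheta$, then $f$ vanishes on one side of that wall. The same statements hold for $u'$.

Up to a common factor, the six values are therefore products of three terms:

* $L$ or $R$, according as $u$ is left or right of $B$;
* $L'$ or $R'$, likewise for $u'$;
* $\hbar$ if $u'$ is left of $u$, and $1$ otherwise.

Their contribution to (3) is
$$(1+\hbar)\bigl[RR'-\alpha(LR'+\hbar L'R)+\alpha^2\hbar LL'\bigr]=(1+\hbar)(R-\alpha L)(R'-\alpha\hbar L').$$
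At least one of $\tilde p_u<\vartheta$ and $\tilde p_{u'}>\vartheta$ holds, so this product vanishes. Thus $\tau_o$ descends to $\mathcal M_{d(o)}$.

**Step 4: evaluation on $\Xi$.** The coefficient of $X^\nu$ in $\tau_o(\Xi_{d(o)})$ is a sum of $f$ over the points of $Z_\nu$ whose types weakly increase within each short interval. Each term is divided by $[k]_\hbar!$ for every maximal run of $k$ equal types within an interval.

Start at such a point in $C_o$, and permute the elements of a run by adjacent transpositions. By admissibility we never cross a wall with $p_u=p_v$, so we stay in $C_o$. Exactly one order of the run has increasing $\tilde p$. By Step 2, each inversion relative to that order contributes a factor $\hbar$. Summing over the orders cancels $[k]_\hbar!$, and what remains is $G_o$. ∎

## 4. Proof of Theorem A

### 4.1. Two cones

Let $U$ be the set of quotient cells of $\lambda$. For a small rational $\delta>0$, take
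$$\phi(c)=\delta c,\qquad \rho_\ell=\ell/r,\qquad \gamma_u=\phi(c(u))-\rho_{j(u)}.$$
There are two kinds of critical wall. The first is $z_u=\rho_{j(u)}$, for $u$ on the main diagonal of its component. The second is $z_u=z_v$, for $u,v$ on equal or adjacent diagonals of one component. On every other wall $z_u-z_v=k$ we have $|p_u-p_v|>\kappa$.

Let $C_\lambda^+$ be the cone on which $z_u-\rho_{j(u)}$ is positive and strictly increases along rows and columns. Let $C_\lambda^-$ be the opposite cone with the same apex. Both are regions. Both are admissible, because equality at two cells on one diagonal forces equality throughout a $2\times2$ square.

The constants $\gamma_u$ increase along rows and decrease along columns. Hence the sorted points of $C_\lambda^+$ correspond bijectively to $\operatorname{Tab}(\lambda)$. Those of $C_\lambda^-$ correspond to fillings with $T(u)<j(u)$ that decrease strictly along rows and weakly along columns.

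Up to constant monomials, $w$ equals $q^{\sum\lfloor T(u)\rfloor}$ on the first cone and $t^{-\sum\lfloor T(u)\rfloor}$ on the second. Consequently, up to nonzero scalars,
$$G(C_\lambda^+)=\prod_js_{\lambda^{(j)}}\Bigl[\sum_{k\ge0}q^kX_{j+k}\Bigr],\qquad G(C_\lambda^-)=\prod_js_{\lambda^{(j)}}\Bigl[-\sum_{k\ge1}t^kX_{j-k}\Bigr].\tag{6}$$
The substitutions in (H1) and (H2), respectively, send these to $\mathbf s_\lambda$. In particular, each family is a basis.

Let $o$ be the apex of $C_\lambda^+$, and put $F_\lambda=G_o$. The type of $u$ at $o$ is $c(u)$. Throughout $C_\lambda^+$, the condition $0<\tilde p_u-\tilde p_v<\kappa$ is equivalent to $u\to v$. By Step 2 above, $w_o$ is a constant multiple of
$$\prod_u\omega_{c(u)}(\ell_u)\prod_{u\to v}\hbar^{\lceil z_v-z_u\rceil},\qquad\text{where }\rho_{\ell_u}<z_u<\rho_{\ell_u+1}.$$
In a sorted tied pair with $u\to v$, the element $v$ lies to the left. So $\lceil z_v-z_u\rceil=\lceil(T(v)-T(u))/r\rceil$ in all cases. Hence
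$$F_\lambda=(\text{a monomial})\cdot\sum_{T\in\operatorname{Tab}(\lambda)}\operatorname{wt}(T)X^T.\tag{7}$$
This series converges, since $\operatorname{wt}(T)\in q^{\sum\lfloor T(u)\rfloor}\hbar^{\mathbb Z}$, and it is nonzero. Lemma 2.1 and Proposition 3.1 now give the following.

**Corollary 4.1.** *For any choice of data and any admissible region, $G_o\in\mathbb KF_\mu$ if $d(o)=d(\mu)$. If $d(o)$ is not of this form, then $G_o=0$.*

### 4.2. Triangularity

Suppose that $d(\mu)$ is obtained from $d(\lambda)$ by weakly increasing its elements. We claim that $\mu\ge\lambda$.

A quotient cell of type $c$ moves an element of $\mathcal B$ from $c$ to $c+r$. It therefore adds cells of contents $c,\dots,c+r-1$ to the partition. So for every $k$, the partition $\mu$ has at least as many cells of content $\ge k$ as $\lambda$ has. Writing $b_a(\lambda)=\lambda_a-a+1$, this says
$$\sum_a(b_a(\mu)-k)_+\ge\sum_a(b_a(\lambda)-k)_+.$$
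Taking $k=b_N(\mu)$ gives $\sum_{a\le N}\mu_a\ge\sum_{a\le N}\lambda_a$, which proves the claim.

At a vertex in $\overline{C_\lambda^+}$ we have $c_u\ge c(u)$ for all $u$, with equality throughout only at the apex. In $\overline{C_\lambda^-}$ the inequalities are reversed. Corollary 4.1 gives
$$G(C_\lambda^+)\in F_\lambda+\sum_{\mu>\lambda}\mathbb KF_\mu,\qquad G(C_\lambda^-)\in\sum_{\mu\le\lambda}\mathbb KF_\mu .$$
The first relation shows that the $F_\lambda$ are symmetric in each alphabet and form a basis. Both triangular matrices are then invertible.

By (6), the functions satisfying (H1) form the span of the $F_\mu$ with $\mu\ge\lambda$. Those satisfying (H2) form the span of the $F_\mu$ with $\mu\le\lambda$. The intersection of these spans is $\mathbb KF_\lambda$.

### 4.3. Normalization

The tableaux contributing to $X_{0,1}^n$ are $T_0+r\pi$, where $\pi$ is a reverse plane partition on the quotient. Their weights relative to $T_0$ are $\prod_u(q^r\hbar^{e(u)})^{\pi(u)}$, where
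$$e(u)=\#\{v:v\to u\}-\#\{v:u\to v\}-\#\{j\bmod r:\sigma_j>c(u)\}.$$
Write $c=c(u)$ and $\mathcal B=\mathcal B(\lambda)$. We claim that
$$e(u)=-\#\bigl(\mathcal B\cap[c,c+r)\bigr).\tag{8}$$

Let $d_k$ be the multiplicity of $k$ in $d(\lambda)$. The description of quotient cells in §4.2 gives
$$d_k-d_{k-r}-\mathbf 1_{k\le\sigma_k}=-\mathbf 1_{k\in\mathcal B}.\tag{9}$$
For $c<k<c+r$, the component of colour $k$ contributes exactly the left side of (9) to $e(u)$.

If $u$ lies in column $a$ and row $b$, its own component contributes
$$\bigl(d_c-1-\min(a,b)+\min(a+1,b)\bigr)-\bigl(\min(a,b)+d_{c-r}-\min(a,b+1)\bigr)-\mathbf 1_{a<b}.$$
This equals $d_c-d_{c-r}-\mathbf 1_{a\le b}$, which is the left side of (9) for $k=c$. This proves (8).

In particular, $e(u)$ is constant along diagonals. Gansner's formula [Ga] states that, for weights $\beta_u$ constant along diagonals,
$$\sum_\pi\prod_u\beta_u^{\pi(u)}=\prod_{\text{hooks }\mathsf h}\Bigl(1-\prod_{u\in\mathsf h}\beta_u\Bigr)^{-1}.$$

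A hook in the quotient corresponds to a pair $k<k'$ with $k\notin\mathcal B$, $k'\in\mathcal B$ and $k\equiv k'\pmod r$. Its cells have types $k,k+r,\dots,k'-r$. The same pair indexes a cell of $\lambda$ with hook length $k'-k$ and leg length $\#(\mathcal B\cap[k,k'))$. By (8), the weight of the hook is
$$q^{k'-k}\hbar^{-\operatorname{leg}}=q^{\operatorname{arm}+1}t^{-\operatorname{leg}}.$$
Together with (7), this proves Theorem A. ∎

## 5. Nabla operators and the proof of Theorem B

### 5.1. Nabla moves the folds

Given any data as in §3.1, keep $\rho$ and $\gamma$. Replace $\phi$ by $\phi'=\phi+\psi-\psi_0$, where $\psi_0$ is any integer. Then $\kappa'=\kappa+m$.

The numbers $\kappa$ and $\theta_j$ change by integers. So a fold is a critical wall exactly when the corresponding new fold is one. For a region $C$, let $C'$ be the set lying on the corresponding sides of the new critical walls.

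**Proposition 5.1.** *If $C$ is admissible, then $C'$ is a region and*
$$G(C')=\hbar^{m\binom n2}\,\nabla^{\mathbf m}G(C).$$

*Proof.* The position of a vertex relative to each fold depends only on its types $(c_u)$. The vertices of the two arrangements therefore correspond, by a map $o\mapsto o'$ preserving types.

We have $o'-o\in\mathbb Z^U$. Translation by $o'-o$ identifies the local fold arrangements and the cones $C_o$ and $C'_{o'}$. In particular, $C'$ is nonempty. The translation also preserves $Z_\nu$ and local sortedness.

At $o$, each expression (5) has the form $\phi(c)-\phi(c')$. Under the translation, the corresponding bracket in $w_o$ increases by $\psi(c)-\psi(c')$ if $c>c'$, and is otherwise unchanged. Thus $G_{o'}=\chi G_o$, where
$$\chi=\prod_{u,j}q^{(\psi(c_u)-\psi(\sigma_j))_+}\,t^{(\psi(\sigma_j)-\psi(c_u))_+}\prod_{u\ne v}\hbar^{(\psi(c_v+r)-\psi(c_u))_+-(\psi(c_v)-\psi(c_u))_+}.$$
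By Corollary 4.1, it suffices to identify $\chi$ when $d(o)=d(\lambda)$.

Each summand of $\psi$ is nondecreasing, so the exponents of $\chi$ are linear in the $m_i$. We may therefore assume $\psi(c)=\lceil(c-i)/r\rceil$. Put $P_u=\psi(c_u)$. The last product in $\chi$ is then $\hbar$ raised to the power
$$\binom n2+\#\{\{u,v\}:u\neq v,\ P_u=P_v\}.$$

Among the contents $c_u,\dots,c_u+r-1$, the one of colour $i$ is $i+rP_u$. On the diagonal of content $i+rP$, the first cell outside the core has column and row indices
$$\#\{b\notin\mathcal B(\mathrm{core}):b\le i+rP\}=\sum_j(P-\psi(\sigma_j))_+,$$
$$\#\{b\in\mathcal B(\mathrm{core}):b>i+rP\}=\sum_j(\psi(\sigma_j)-P)_+.$$
Each further step along that diagonal multiplies the character by $\hbar$. Hence $\chi$ is $\hbar^{\binom n2}$ times the eigenvalue of $\nabla_i$ on $H_\lambda$. ∎

### 5.2. A simplex

Take $U=\{1,\dots,n\}$ and $\phi(c)=\delta c$, with $\delta>0$ small. Put $\rho_\ell=\ell/r$, except that for $\ell\equiv j+1\pmod r$ we put
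$$\rho_\ell=\frac{\ell-1}r+\delta\bigl(\sigma_{j+1}-\sigma_j+r(n-1)\bigr).$$
The hypotheses of Theorem B make $\rho$ strictly increasing. Put $\gamma_a=\theta_j-\rho_j-(a-1)\kappa$.

On the wall $z_a=\rho_\ell$, the value of $p_a-\theta_\ell$ is $-(a-1)\kappa$ if $\ell=j$, and $(n-a)\kappa$ if $\ell=j+1$. For every other $\ell$ it has the sign of $\ell-j$.

The critical walls are therefore the facets of the simplex
$$C=\{\rho_j<z_1<\dots<z_n<\rho_{j+1}\}.$$
No wall has $p_a=p_b$, so $C$ is admissible. On $C$ we have $w=1$, and sorted points have no ties. Hence $G(C)=e_n[X_j]$.

Apply Proposition 5.1 with $\psi_0=\psi(\sigma_j)$. Then $\theta'_\ell=\theta_\ell+N_\ell$, and
$$C'=\{z_1>\rho_j,\quad z_{a+1}>z_a-m,\quad z_n<\rho_{j+1}+N_{j+1}\}.$$
The sorted points of $C'$ correspond to the sequences $T$ in Theorem B. The equality $T_{a+1}=T_a-rm$ is excluded, because sorting breaks that tie towards the outside of $C'$.

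The new value of $p_a-\theta'_\ell$ on $z_a=\rho_\ell$ is the old value with $\ell$ replaced by $\ell-rN_\ell$. The factors $q$ and $t$ in (4) therefore multiply to $\prod_a\Omega(\lfloor T_a\rfloor)$. The two critical walls of this kind contribute to neither expression.

It remains to count the factors $\hbar$. Fix $a<b$ and put $x=(T_b-T_a)/r$. On the wall $z_b-z_a=k$ we have $p_b-p_a=k-(b-a)\kappa$. This lies in $[0,\kappa')$ exactly when $1\le k\le m$. Its negative lies in $[0,\kappa')$ exactly when $-m<k\le0$.

With ties sorted, the pair contributes the exponent
$$\#\{1\le k\le m:k>x\}+\#\{-m<k\le0:k<x\}=m+\#\{0\le k<m:0<x+k<m\}.$$
The total exponent is $m\binom n2+\operatorname{dinv}(T)$. Theorem B follows. ∎

## 6. Proof of Theorem C

The proof of (1) is independent of §§2–5, and this section has its own notation.

Let $W=G(r,1,n)$ and $R=\mathbb C[x^r,xy,y^r]$, so that $S^W=(R^{\otimes n})^{S_n}$. Let $\mathfrak m\subset S^W$ be the ideal of invariants without constant term. Projection onto the isotypic component containing $A^m$ shows that the space of minimal generators of $(SA)^m$ is $A^m/\mathfrak mA^m$.

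We bound its Hilbert series from above by (1), and then bound its dimension from below.

### 6.1. Leading coefficients of $A^m$

Let $M_m\subset\mathbb C[x,y]$ be spanned by the monomials $x^\alpha y^\beta$ with
$$\alpha-\beta\equiv mi\pmod r,\qquad (r-i)\alpha+i\beta\ge mi(r-i).$$
Then $A$ is the alternating part of $M_1^{\otimes n}$.

Let $\overline A_m$ consist of the elements of $M_m^{\otimes n}$ that transform by $\operatorname{sgn}^m$ under $S_n$ and lie in $(x_a-x_b,y_a-y_b)^m$ for all $a\ne b$. Clearly $A^m\subset\overline A_m$.

Put $u=x^r$ and $\xi=xy$. These are étale coordinates where $x\ne0$. We have
$$M_m=x^{m(i-r)}\bigoplus_{v\in\mathbb Z}u^v\xi^{e_m(v)}\mathbb C[\xi],\qquad e_m(v)=(r-i)(m-v)_++i(-v)_+.$$
The monomial $x^{m(i-r)}u^v\xi^{e_m(v)}$ has weight $\mu(v)$.

Suppress the factor $(x_1\cdots x_n)^{m(i-r)}$, and write elements of $\overline A_m$ as $f=\sum_{v\in\mathbb Z^n}f_v(\xi)u^v$. Order the exponents lexicographically. Leading exponents are weakly decreasing. For such a $v$ and a subspace $\mathcal V\subset\overline A_m$, put
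$$\operatorname{in}_v\mathcal V=\{f_v: f\in\mathcal V,\ f_{v'}=0\text{ for all }v'>v\}.$$
Each bidegree is finite-dimensional, so these spaces determine the Hilbert series of a bigraded $\mathcal V$.

Let $\Lambda_v=\mathbb C[\xi_1,\dots,\xi_n]^{\operatorname{Stab}(v)}$ and
$$\pi_v^{(m)}=\prod_a\xi_a^{e_m(v_a)}\prod_{a<b}(\xi_a-\xi_b)^{(m-v_a+v_b)_+}.$$
For $0\le l<m$, define $v^{[l]}$ by $v_a^{[l]}=\lfloor(v_a+l)/m\rfloor$. Then
$$v=\sum_lv^{[l]},\qquad \pi_v^{(m)}=\prod_l\pi^{(1)}_{v^{[l]}},\qquad \Lambda_v=\operatorname{span}\prod_l\Lambda_{v^{[l]}}.\tag{10}$$
The second identity holds because $e_m(v_a)=\sum_le_1(v_a^{[l]})$, and because $v_a^{[l]}=v_b^{[l]}$ for exactly $(m-|v_a-v_b|)_+$ values of $l$. The third holds because the rings on the right together contain the power sums of every set $\{\xi_a:v_a\ge K\}$.

**Lemma 6.1.** *We have $\operatorname{in}_vA^m=\operatorname{in}_v\overline A_m=\pi_v^{(m)}\Lambda_v$. In particular, $A^m=\overline A_m$.*

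*Proof.* Let $f\in\overline A_m$ have leading exponent $v$, and fix $a<b$. Let $g$ be the sum of the terms of $f$ whose exponents agree with $v$ outside $a,b$ and have the same sum in those two positions. By homogeneity, $g\in(u_a-u_b,\xi_a-\xi_b)^m$.

By symmetry and the maximality of $v$, the polynomial $g$ is a monomial times a form of degree $v_a-v_b$ in $u_a,u_b$. Expand it in powers of $\xi_a-\xi_b$. The coefficient of the $k$-th power is divisible by $(u_a-u_b)^{m-k}$, so it vanishes if $k<m-v_a+v_b$.

Hence $\pi_v^{(m)}$ divides $f_v$. Both transform by $\operatorname{sgn}^m$ under $\operatorname{Stab}(v)$, so the quotient lies in $\Lambda_v$.

Conversely, for $m=1$, antisymmetrizing $\pi_v^{(1)}gu^v$ with $g\in\Lambda_v$ gives every required leading coefficient. For general $m$, multiply such elements and use (10). ∎

### 6.2. Leading coefficients of $\mathfrak mA^m$

Fix a weakly decreasing $v$. For an integer $K\notin[0,m]$, define index sets $I_K,B_K$ by

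* $I_K=\{a:v_a\ge K\}$ and $B_K=\{b:K-m\le v_b<K\}$, if $K>m$;
* $I_K=\{a:v_a\le K\}$ and $B_K=\{b:K<v_b\le K+m\}$, if $K<0$.

For $k\ge0$, put
$$\varrho_{K,k}=\sum_{a\in I_K}\xi_a^k\prod_{b\in B_K}(\xi_a-\xi_b)\in\Lambda_v.$$

**Lemma 6.2.** *The space $\operatorname{in}_v(\mathfrak mA^m)$ contains $\pi_v^{(m)}$ times the ideal of $\Lambda_v$ generated by all the $\varrho_{K,k}$ and by the power sums $p_k(\xi)$ with $k\ge1$.*

*Proof.* The power sums lie in $\mathfrak m$, so we need only treat $\varrho_{K,k}$.

First let $m=1$ and $K\ge2$. Write $B=B_K$, and let $B^c$ be its complement. Put $s=|I_K|$, which we may assume is positive. Set $g(\xi)=\xi^k\prod_{b\in B}(\xi-\xi_b)$ and
$$\Theta=\sum_{\substack{I\subset B^c\\|I|=s}}\ \Bigl(\prod_{a\in I}u_a\Bigr)\sum_{a\in I}g(\xi_a).$$
Since $g(\xi_b)=0$ for $b\in B$, we have
$$\Theta=\sum_{l=0}^{s-1}(-1)^l\,e_{s-1-l}(u_c:c\in B^c)\sum_{a=1}^nu_a^{l+1}g(\xi_a),$$
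where $e_{s-1-l}$ is an elementary symmetric polynomial. The inner sum now runs over all $n$ indices. Expanding $g$ in powers of $\xi$ shows that $\Theta\in\mathfrak mR^{\otimes n}$.

Let $v'$ be the restriction of $v$ to $B^c$, with the entries in $I_K$ lowered by one. The value $K-1$ does not occur in $v|_{B^c}$, so no two blocks of equal entries merge. Also $e_1(v'_a)=e_1(v_a)$, because $K\ge2$.

Choose an alternant $f'\in M_1^{\otimes B^c}$ with leading exponent $v'$. Choose an alternant $f''\in M_1^{\otimes B}$ all of whose $u$-exponents equal $K-1$. Products of the leading coefficients of such $f'$ and $f''$ span $\pi_v^{(1)}\Lambda_v$.

The antisymmetrization of $\Theta f'f''$ lies in $\mathfrak mA$. Before antisymmetrization, this product is alternating in $B$ and in $B^c$ separately. Its leading exponent on $B^c$ is $v|_{B^c}$.

Adjoining a fixed multiset of entries preserves the lexicographic order of decreasingly sorted sequences. So the antisymmetrization has no exponent above $v$. Only permutations preserving $B$ contribute to its coefficient at $v$. That coefficient is $|B|!\,|B^c|!\,\varrho_{K,k}$ times the leading coefficients of $f'$ and $f''$, as required.

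For $m=1$ and $K\le-1$, use $y_a^r=\xi_a^ru_a^{-1}$ in place of $u_a$ in $\Theta$. Raise the entries in $I_K$ by one, and give $f''$ the exponents $K+1$. The same argument applies, because $e_1(v)=e_1(v+1)+r$ for $v\le-1$.

Now let $m$ be arbitrary. If $K>m$, choose $l$ with $m\mid K+l$, and put $K'=(K+l)/m\ge2$. If $K<0$, choose $l$ with $m\mid K+1+l$, and put $K'=(K+1+l)/m-1\le-1$. In either case $\varrho_{K,k}$ is the polynomial $\varrho_{K',k}$ attached to $v^{[l]}$ in the case $m=1$. Multiply by leading coefficients for the other $m-1$ factors, and use (10). ∎

### 6.3. The upper bound

Let $d_K$ be the multiplicity of $K$ in $v$, and put $D=d_0+\dots+d_m$. Consider the $n$ homogeneous elements
$$p_1,\dots,p_D,\qquad \varrho_{K,k}\quad(K\notin[0,m],\ 0\le k<d_K).\tag{11}$$
We show that they have no common zero other than the origin.

At a common zero, we claim that for $K>m$ every $\xi_a$ with $a\in I_K$ equals some $\xi_b$ with $b\in B_K$. Use downward induction on $K$. By the claim for $K+1$, each exceptional value is taken by some $\xi_a$ with $v_a=K$. So there are at most $d_K$ exceptional values $\eta$. The equations $\varrho_{K,k}=0$ read
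$$\sum_\eta n_\eta\,\eta^k\prod_{b\in B_K}(\eta-\xi_b)=0\qquad(0\le k<d_K),$$
where the $n_\eta$ are positive integers and the products are nonzero. By the Vandermonde determinant, there are no exceptional values.

The same argument works for $K<0$. Thus every $\xi_a$ equals some $\xi_b$ with $0\le v_b\le m$, and there are at most $D$ distinct values. The equations $p_1=\dots=p_D=0$ now force all values to vanish, again by Vandermonde.

So either one of the elements (11) is a nonzero constant, or they form a regular sequence in the polynomial ring $\Lambda_v$. In both cases the quotient has Hilbert series
$$Q_v=\binom{D}{d_0,\dots,d_m}_\hbar\ \prod_{\substack{K\notin[0,m]\\ d_K>0}}\binom{|B_K|+d_K-1}{d_K}_\hbar,$$
where a factor with $B_K=\varnothing$ is zero. By Lemmas 6.1 and 6.2, we have coefficientwise
$$\operatorname{Cat}^{(m)}(q,t)\le\sum_{v_1\ge\dots\ge v_n}Q_v\prod_a\mu(v_a)\prod_{a<b}\hbar^{(m-v_a+v_b)_+}.\tag{12}$$

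To identify the right side with (1), we show that $Q_v$ counts the rearrangements of $v$ allowed in (1). Each rearrangement is weighted by one factor $\hbar$ for each pair $a<b$ with $1\le v_b-v_a\le m$.

Every word in $0,\dots,m$ is allowed, and these words give the multinomial coefficient. Deleting all occurrences of a largest letter $K>m$ from an allowed word leaves an allowed word. Conversely, runs of $K$ may be inserted exactly in front of the $|B_K|$ letters in $[K-m,K)$. An occurrence inserted in front of the $s$-th such letter contributes $\hbar^{s-1}$. This gives the stated binomial coefficient.

Likewise, runs of a smallest letter $K<0$ are inserted immediately after letters in $(K,K+m]$, and give the same binomial coefficient. Hence the right side of (12) is the right side of (1).

The substitution $\nu_a=v_a+m(a-1)$ turns the sequences in (1) into the sequences
$$0\le\nu_1\le\dots\le\nu_n\le mn.\tag{13}$$
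There are $\binom{mn+n}{n}$ of them. Formula (1) therefore follows from the next proposition.

### 6.4. The lower bound

**Proposition 6.3.** $\dim A^m/\mathfrak mA^m\ge\binom{mn+n}{n}$.

For $r=2$ this is known from Cherednik algebras [Go, St]. We give a direct proof for all $r$ and $i$.

*Proof.* Let $V$ be a $\mathbb Z/r$-graded vector space, and let $\zeta\in\mathbb C^{\mathbb Z/r}$ act on $V_j$ by $\zeta_j$. A *framed representation with parameter $\zeta$* consists of operators $X,Y$ of degrees $1,-1$, a vector $I\in V_0$ and a covector $J\in V_0^*$, satisfying
$$[Y,X]+IJ=\zeta.$$
It is *stable* if $I$ generates $V$ under $X$ and $Y$. We use the following standard facts about quiver varieties [Na, CB, Ku].

* The group $\prod_jGL(V_j)$ acts freely on stable quadruples, and the map $[Y,X]+IJ$ is smooth there.
* The stable representations with parameter $c\zeta$, for $c\in\mathbb C$, have a moduli space $\mathcal Y$. It is smooth over the $c$-line and projective over the affine quotient.
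* If every $\dim V_j=n$, the fibre $\mathcal Y_0$ parametrizes the $\mathbb Z/r$-graded ideals of $\mathbb C[x,y]$ with quotient isomorphic to $V$. It is irreducible, and projective and birational over $\operatorname{Spec}S^W$.

Take $\dim V_j=n$ for all $j$. Take $\zeta_i=1-n$ and $\zeta_{i+1}=n$, with all other $\zeta_j=0$. Put $\mathcal L=\det V_i$ and $\Gamma_m=\Gamma(\mathcal Y,\mathcal L^m)$.

**Step 1: generators of $\Gamma_m$.** Words $w_1,\dots,w_n$ of degree $i$ in $X,Y$ give a section
$$w_1I\wedge\dots\wedge w_nI\in\Gamma_1.\tag{14}$$
These sections generate $\mathcal L$.

Over configurations of $n$ points with distinct free orbits, evaluation at the points trivializes $V_i$. This identifies sections of $\mathcal L^m$ on $\mathcal Y_0$ with rational functions transforming under $W$ like $A^m$. The restrictions of the sections (14) span $A$.

Let $f$ be a section of $\mathcal L^m$ on $\mathcal Y_0$, and let $\operatorname{val}$ be a valuation that is nonnegative on $S$. By properness it has a centre on $\mathcal Y_0$. Some $a\in A$ generates $\mathcal L$ at that centre, so $\operatorname{val}(f)\ge m\operatorname{val}(a)$. Apply this to three kinds of valuation:

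* orders of vanishing along divisors;
* orders of vanishing along the diagonals $x_a=x_b$, $y_a=y_b$;
* the monomial valuations giving $(x_a,y_a)$ the weights $(r-i,i)$.

We obtain $f\in\overline A_m$. By Lemma 6.1, $\Gamma(\mathcal Y_0,\mathcal L^m)=A^m$.

Products of the sections (14) show that $\Gamma_m/c\Gamma_m=A^m$. Similarly $\Gamma_0/c\Gamma_0=S^W$, because traces of words on $V_0$ lift the polarized power sums, which generate $S^W$.

Give $X,Y,I,J,c$ the degrees $1,1,0,2,2$. By projectivity, the resulting grading of $\Gamma_m$ is bounded below. Graded Nakayama shows that $\Gamma_m$ is generated over $\Gamma_0$ by $\dim A^m/\mathfrak mA^m$ elements.

**Step 2: a projective space in the fibre $c=1$.** Let $P$ have basis $b_0,\dots,b_{r(n-1)}$, with $b_k$ in degree $i+k$. Put
$$Xb_k=b_{k+1},\qquad Yb_{k+1}=(\zeta_i+\dots+\zeta_{i+k})\,b_k,$$
where basis vectors outside the range are zero. The partial sums are nonzero for $k<r(n-1)$, and zero for $k=r(n-1)$. Thus $[Y,X]=\zeta$ and $P$ is simple. Also $\dim P_i=n$, and every other $\dim P_j=n-1$.

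There is a stable framed representation $N$ with parameter $\zeta$, with $N_i=0$ and all other graded pieces of dimension one. Indeed, $\mathbb C[x,y]/(x^i,xy,y^{r-i})$ is such a representation with parameter $0$. Smoothness gives one for every small parameter, and we then rescale.

Make $P\oplus N$ an extension of $N$ by $P$, with $J=0$ on $P$. This amounts to choosing
$$\eta=(X',Y',I')\in\operatorname{Hom}_1(N,P)\oplus\operatorname{Hom}_{-1}(N,P)\oplus P_0,$$
subject to a linear equation with values in $\operatorname{Hom}_0(N,P)$. The subscripts on $\operatorname{Hom}$ denote degrees.

Call $\eta$ *split* if $P$ has a graded $X,Y$-stable complement containing $I$. The split $\eta$ form the image of a linear map from $\operatorname{Hom}_0(N,P)$. Now
$$\dim\operatorname{Hom}_{\pm1}(N,P)=\dim\operatorname{Hom}_0(N,P)+1,\qquad \dim P_0=n-1.$$
So there is an $(n+1)$-dimensional space $E$ of solutions containing no nonzero split element.

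Since $P$ is simple and $N$ is stable, every nonsplit extension is stable. We obtain a morphism $\mathbb P(E)=\mathbb P^n\to\mathcal Y$. Because $V_i=P_i$, the bundle $\mathcal L$ pulls back to $\mathcal O(n)$.

**Step 3: restriction is surjective.** The universal extension $\operatorname{Hom}(E,P)\oplus N$ is generated by its vector $I$. Otherwise it would have a homomorphism onto $P$ that kills $I$ and is nonzero on $\operatorname{Hom}(E,P)$. By Schur's lemma, its restriction there would be evaluation at some $\eta\ne0$. That $\eta$ would be split, a contradiction.

Hence the linear maps $\eta\mapsto wI$, for words $w$ of degree $i$, span $\operatorname{Hom}(E,P_i)$. The sections (14) therefore span all forms of degree $n$ on $E$. It follows that
$$\Gamma_m\longrightarrow\Gamma(\mathbb P^n,\mathcal O(mn))$$
is surjective. Elements of $\Gamma_0$ restrict to constants. So $\Gamma_m$ needs at least $\binom{mn+n}{n}$ generators over $\Gamma_0$, and Step 1 completes the proof. ∎

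### 6.5. The remaining assertions

At $t=q^{-1}$ we have $\hbar=1$ and $\mu(v)=q^{rv-m(r-i)}$. Assertion 1 now follows from (1) and (13).

For assertion 2, apply Theorem B to $\nabla_i^{m+1}$, with the empty core and $j=i-r$. Then $N_b=0$ for $1-r\le b\le j$, and $N_b=m+1$ for $j<b\le0$.

The coefficient of $s_{(n)}[X_0]$ is the coefficient of $X_{0,1}^n$. It comes from the sequences $T=rv$ with $v\in\mathbb Z^n$. The conditions on $T$ become those in (1), and $\Omega(rv_a)=\mu(v_a)$. A pair $a<b$ contributes
$$\#\{0\le k\le m:\ 1\le v_b-v_a+k\le m\}=\operatorname{sc}(v_b-v_a)$$
to $\operatorname{dinv}$. This proves assertion 2.

Finally, let $r=2$, and let $\ell_\lambda$ be the eigenvalue of $\nabla_1$ on $H_\lambda$. By assertion 2, $\operatorname{Cat}^{(m)}=\sum_\lambda a_\lambda\ell_\lambda^m$, with $a_\lambda\in\mathbb K$ independent of $m$. The polynomial $P_{n,m}$ has the same form, by its definition in [Ob, §1.2].

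By [Ob, Theorem B], the two agree for all large $m$. Geometric sequences with distinct nonzero ratios are linearly independent on any tail, so they agree for all $m\ge1$. This completes the proof of Theorem C. ∎
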